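\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rn}{\R^n}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\hn}{\mathcal H^{n-1}}
\newcommand{\ho}{\mathcal H^{1}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

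\title[Crack fronts and crack tips for the Griffith energy]{Minimality of crack fronts and regularity of crack tips for the Griffith energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the opening-mode crack front of isotropic linearised elasticity is the unique minimiser of the Griffith energy for its own Dirichlet data, among cracks of arbitrary geometry. This holds in every dimension $n\geq 3$ if Poisson's ratio lies in $[0,1/3]$, and for all Lam\'e coefficients if $n=2$. In the plane we then prove an $\eps$-regularity theorem at crack tips, with no topological assumption. If the crack of a minimiser is close to a radius of a disc, then near the centre it is a single arc, of class $C^{1,\alpha}$ up to its endpoint for every $\alpha<1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that the classical crack front of fracture mechanics is a global minimiser of the Griffith energy, and that a planar minimiser whose crack resembles a half-line ends with a regular tip. For a closed crack $K$ and a displacement $u$, the energy in an open set $A\subset\Rn$ is
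\begin{equation}\label{G}\tag{G}
G(u,K,A):=\int_{A\sm K}\C e(u):e(u)\dd x+\hn(K\cap A),\qquad \C M=\lambda(\tr M)I+2\mu M .
\end{equation}
Here $e(u)$ is the symmetrised gradient, $\mu>0$, $\lambda+\mu>0$, and $\nu:=\frac{\lambda}{2(\lambda+\mu)}$ is Poisson's ratio. The \emph{crack front} is the half-hyperplane $H:=\{x_2=0,\ x_1\leq0\}$ together with the $\frac12$-homogeneous opening displacement $U$ in \eqref{U}, whose intensity is critical for Griffith's criterion. There are two main results.

The first (Theorem~\ref{thm:front}) holds if
\begin{equation}\label{hyp}
n=2,\qquad\text{or}\qquad n\geq3\ \text{ and }\ 0\leq\nu\leq\tfrac13 .
\end{equation}
It says that every other configuration which agrees with $(U,H)$ outside a bounded set has strictly larger energy. Competitors may kink, branch, split into facets, or have infinitely many components. It follows that Irwin's energy release rate bounds the energy released per unit area by \emph{any} bounded addition to $H$. It also follows that, under a translating load, the incremental scheme of Francfort and Marigo \cite{FM} produces exactly the steady planar growth of the classical theory (Corollary~\ref{cor:irwin}).

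The second (Theorem~\ref{thm:tip}) concerns arbitrary local minimisers in the plane. If $K$ is close to a radius of a disc in the Hausdorff distance, then in a smaller disc $K$ is one arc, of class $C^{1,\alpha}$ up to its endpoint for all $\alpha<1$. Near such a point there are thus no microcracks, side branches or spirals. Nothing is assumed on $u$ or on the topology of $K$.

Weak solutions of the Dirichlet problem for \eqref{G} exist in the space $GSBD$ of Dal Maso \cite{DM}, by \cite{CC21}. Their jump set is essentially closed: this is due to Conti, Focardi and Iurlano \cite{CFI} and Chambolle, Conti and Iurlano \cite{CCI} in the interior, and to Chambolle and Crismale \cite{CC19} up to the Dirichlet boundary. In the plane the crack of these strong solutions is smooth near almost every point \cite{BIL,FLS}. These results leave out the points where a crack ends, which are the ones that govern its growth. The closest work is that of Labourie, Lemenant and Nahon \cite{LLN}. They show that a \emph{connected} planar crack has only lines, triple junctions and opening-mode tips as blow-ups, and they describe it near a tip up to a homeomorphism. The minimality of the tip is recorded there as not established. The energy released by added cracks of general shape has been studied in the plane in \cite{CFM,BCL}.

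For the scalar Mumford--Shah functional, the minimality of the tip is the theorem of Bonnet and David \cite{BD}. A short proof \cite{DDF} followed the solution of the planar Mumford--Shah conjecture \cite{Dea,OAI}, and regularity up to the endpoint is proven in \cite{AM,DFG}. In the scalar case the minimality of the front follows from that of the tip by slicing. This fails in elasticity when $\nu\neq0$, because $U$ carries a stress along the front which planar sections do not see.

The proof of minimality looks at a competitor along every straight line. If a line misses the crack, the integral of the longitudinal strain along it is fixed by the boundary datum. For each direction this gives a competitor for the one-dimensional case of the thin one-phase problem of \cite{CRS}. We solve that problem in Section~\ref{sec:line} with a classical field of extremals (compare \cite{ABD}). In Section~\ref{sec:front} we average over the directions, with one measure that serves three purposes. It reproduces the stress of $U$, through Flamant's formula for the half-plane. It gives a sharp Plancherel inequality for the X-ray transform of the strain, of the type of Reshetnyak's formula (see \cite{Sha}). Finally, it bounds the mean shadow of a crack by its area.

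For the regularity theorem, Section~\ref{sec:annuli} gives a decay estimate in long annuli, in the spirit of Simon's three-annulus lemma \cite{Sim}. The crack faces of $U$ are unstressed, so the linearised problem decouples, and the $J$-integral \cite{BR} removes its two neutral modes. In Section~\ref{sec:tip} we blow up at the smallest scale at which a minimiser still resembles a tip. The limit approaches $U$ at infinity fast enough for the inequality of Section~\ref{sec:front} to apply, so it is an exact tip. Hence there is no smallest scale.

We close with what remains open. We do not know whether the front is minimising for $n\geq3$ and $\nu\notin[0,1/3]$. We do not prove regularity of fronts for $n\geq3$, and we do not classify all planar blow-ups.

\section{Notation and preliminaries}

We write $B_r(x)$ for open balls, $B_r:=B_r(0)$, $\chi$ for indicator functions, and $s_-:=\max\{-s,0\}$. Vectors are split as $x=(x',x'')\in\R^2\times\R^{n-2}$, and $x'$ is identified with $z=x_1+ix_2=re^{i\theta}$, $|\theta|\leq\pi$. The Fourier transform is $\hat f(\zeta)=\int f e^{-ix\cdot\zeta}\dd x$.

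Multiplying all displacements by a constant, we may and do assume $2\mu=1-\nu$. Let $M$ be a symmetric matrix and $M_P$ its restriction, as a quadratic form, to a hyperplane $P$. Minimising over the remaining entries gives
\begin{equation}\label{relax}
\C M:M\geq(1-\nu)|M_P|^2+\nu(\tr M_P)^2 .
\end{equation}

\medskip
\paragraph{\bf Function spaces.}
The space $GSBD^2(A)$ consists of the $v\in GSBD(A)$ for which
\[
G(v,A):=\int_A\C e(v):e(v)\dd x+\hn(J_v\cap A)<\infty .
\]
The jump set $J_v$ is countably rectifiable, with normal $\nn$. We use the following slicing property \cite[Theorems 8.1 and 9.1]{DM}. For every $\xi\in\Sn$ and a.e.\ $y\in\xi^\perp$, the function $t\mapsto v(y+t\xi)\cdot\xi$ is in $SBV_{\rm loc}$, its approximate derivative is $e(v)\xi\cdot\xi$, and it jumps only where $y+t\xi\in J_v$. If $K$ is closed, $u\in H^1_{\rm loc}(A\sm K;\Rn)$ and $G(u,K,A)<\infty$, then $u\in GSBD^2(A)$ and $\hn(J_u\sm K)=0$.

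\medskip
\paragraph{\bf The crack front.}
Let $\kappa:=1/(2\sqrt\pi)$ and let $U=(U_1,U_2,0,\dots,0)$ be given by
\begin{equation}\label{U}
U_1+iU_2:=\frac{\kappa}{1-\nu}\Big((3-4\nu)\sqrt z-\frac{z}{2\sqrt{\bar z}}-\frac{\sqrt{\bar z}}2\Big).
\end{equation}
Its jump across $\{x_2=0\}$ is $8\kappa\sqrt{(x_1)_-}\,e_2$. With $Z(z):=\kappa z^{-1/2}$, the nonzero entries of the symmetric matrix $\Sigma:=\C e(U)$ are
\begin{equation}\label{stress}
\begin{gathered}
\Sigma_{11}=\re Z-x_2\im Z',\qquad \Sigma_{22}=\re Z+x_2\im Z',\qquad\Sigma_{12}=-x_2\re Z',\\
\Sigma_{jj}=\nu(\Sigma_{11}+\Sigma_{22})\quad\text{for }j\geq3 .
\end{gathered}
\end{equation}
For $n=2$ we have $\Sigma=\operatorname{cof}\mathrm D^2w_0$, where $w_0$ and $w_1$ are the Airy functions of the opening and sliding modes:
\begin{equation}\label{modes}
w_0:=r^{3/2}W_0(\theta),\quad W_0:=\tfrac{4\kappa}3\cos^3\tfrac\theta2,\qquad w_1:=-4\kappa\, r^{3/2}\sin\tfrac\theta2\cos^2\tfrac\theta2 .
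\end{equation}
A \emph{crack tip} is a pair obtained from $(\pm U,H)$, with $n=2$, by rotating and translating the plane and adding an infinitesimal rigid motion. Its \emph{vertex} is the endpoint of the half-line.

\medskip
\paragraph{\bf Minimisers in the plane.}
A \emph{pair} in an open set $\Omega\subset\R^2$ consists of a relatively closed set $K$ and of $u\in H^1_{\rm loc}(\Omega\sm K;\R^2)$, with locally finite energy.

\begin{definition}
Let $(u,K)$ be a pair with $\ho(K\cap B_r(x))>0$ for all $x\in K$ and $r>0$. It is a \emph{minimiser} if $G(u,K,B)\leq G(v,L,B)$ for every disc $B\Subset\Omega$ and every pair $(v,L)$ equal to $(u,K)$ outside $B$. It is a \emph{topological minimiser} if this is required only when $L$ separates any two points of $\Omega\sm(K\cup B)$ that are separated by $K$.
\end{definition}

By \cite{CFI}, weak solutions of the Dirichlet problem are minimisers in this sense. Both classes are invariant under the \emph{rescaling at $(x,r)$}, which replaces $(u,K)$ by $(r^{-1/2}u(x+r\,\cdot),(K-x)/r)$. Removing a disc shows that $G(u,K,B_r(x))\leq2\pi r$.

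We say that $(u_j,K_j)\to(u,K)$ in $\Omega$ if $K_j\to K$ locally in the Hausdorff distance and, on each component of $\Omega\sm K$, $u_j-a_j\to u$ in $L^2_{\rm loc}$ for suitable rigid motions $a_j$. The pairs may be defined on open sets that eventually contain each compact subset of $\Omega$.

\medskip
\paragraph{\bf Some known results.}
The following three theorems are used only in Sections~\ref{sec:annuli} and~\ref{sec:tip}.

\begin{theorem}[\cite{LL}; see also {\cite[Section 2]{LLN}}]\label{thm:comp}
Every sequence of topological minimisers has a subsequence converging to a topological minimiser $(u,K)$. Along it, $\ho(K\cap A)\leq\liminf_j\ho(K_j\cap A)$ for all open $A\Subset\Omega$.
\end{theorem}

\begin{theorem}[a case of {\cite[Theorem 1]{LLN}}]\label{thm:LLN}
A topological minimiser in $\R^2$ whose crack is a half-line is a crack tip.
\end{theorem}

\begin{theorem}[\cite{FLS}]\label{thm:FLS}
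There is $\eps_*>0$ with the following property. Let $(u,K)$ be a minimiser in $B_1$ with $0\in K$, and let $K$ lie in a strip of half-width at most $\eps_*$ around a line through $0$. Assume that the mean rigid motions of $u$ on the two sides of the thinnest such strip differ by at least $1/\eps_*$ on $K$. Then $K$ is a $C^{1,1/4}$ graph in $B_{\eps_*}$, with norm at most $1/\eps_*$.
\end{theorem}

The bound on the norm comes from the decay of flatness by which the theorem is proven.

We also recall a standard bootstrap. Suppose that the crack of a topological minimiser is a $C^{1,\alpha}$ graph in a disc. On each side, $\sigma:=\C e(u)$ solves $\operatorname{div}\sigma=0$ with $\sigma\nn=0$ on $K$, so it is H\"older continuous up to $K$. Inner variations show that, up to sign, the curvature of $K$ equals the jump of $\sigma:e(u)$. Iterating with the Schauder estimates \cite{ADN} we obtain:
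\begin{equation}\label{boot}
\begin{minipage}{0.85\textwidth}
$K$ is smooth and $\sigma$ is smooth up to $K$ from each side, with bounds in smaller discs that depend only on the $C^{1,\alpha}$ norm of the graph.
\end{minipage}
\end{equation}

\section{A sharp inequality for openings on a line}\label{sec:line}

For $f\in H^{1/2}(\R)$ with compact support, let $[f]^2:=\frac1{2\pi}\int|k||\hat f(k)|^2\dd k$ and
\begin{equation}\label{delta}
\delta(f):=\frac4\pi\Big([f]^2-\int_0^\infty\frac{f(s)}{\sqrt s}\dd s\Big)+\int_\R\big(\chi_{\{\sqrt{s_-}+f\neq0\}}-\chi_{\{s<0\}}\big)\dd s .
\end{equation}
The seminorm $[f]$ is invariant under linear changes of variable.

\begin{lemma}\label{lem:line}
We have $\delta(f)\geq0$. If $\delta(f_j)\to0$ and $f_j\to f$ in $L^1_{\rm loc}(\R)$, then $\sqrt{s_-}+f$ is either $0$ or $\pm\sqrt{(s-s_0)_-}$ for some $s_0\in\R$. In particular, for $f$ with compact support, $\delta(f)=0$ only if $f=0$.
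\end{lemma}

\begin{proof}
On the half-plane $\{(s,h):h>0\}$ let $V:=\im\sqrt{s+ih}$. This function is harmonic and has trace $\sqrt{s_-}$. Moreover $\partial_hV(s,0)$ equals $1/(2\sqrt s)$ for $s>0$ and $0$ for $s<0$. For $q\in\R$ set
\[
P(h,q):=\frac{(-2q^3,\,hq)}{4q^4+h^2},\qquad A_1(h,q):=-\frac14\log(4q^4+h^2),\qquad A_2(h,q):=\frac12\arctan\frac{2q^2}h .
\]
One checks that $\nabla V=P(h,V)$, $\partial_qA_i=2P_i$ and $\partial_hA_2=-|P|^2$. Hence every $\Psi\in H^1_{\rm loc}$ satisfies
\begin{equation}\label{null}
|\nabla\Psi|^2=|\nabla\Psi-P(h,\Psi)|^2+\partial_s\big(A_1(h,\Psi)\big)+\partial_h\big(A_2(h,\Psi)\big).
\end{equation}
Take $\Psi=V+F$, where $F\in H^1$ has bounded support and trace $f$. For a.e.\ $s$,
\[
A_2(h,\Psi(s,h))\to\tfrac\pi4\chi_{\{\Psi(s,0)\neq0\}}\qquad\text{as }h\to0 ,
\]
because $\Psi(s,h)^2/h\leq\int_0^h|\partial_h\Psi|^2\to0$ when $\Psi(s,0)=0$. Subtract from \eqref{null} the same identity for $V$, integrate over $\{h>h_0\}$, and let $h_0\to0$. Since $2\int\nabla V\cdot\nabla F=-\int_0^\infty s^{-1/2}f\dd s$, we find
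\[
\int|\nabla F|^2-\int_0^\infty\frac f{\sqrt s}\dd s+\frac\pi4\int_\R\big(\chi_{\{\sqrt{s_-}+f\neq0\}}-\chi_{\{s<0\}}\big)\dd s=\int|\nabla\Psi-P(h,\Psi)|^2 .
\]
The infimum of $\int|\nabla F|^2$ is $[f]^2$, as one sees by cutting off the harmonic extension. Therefore
\[
\delta(f)=\frac4\pi\inf_F\int|\nabla\Psi-P(h,\Psi)|^2\geq0 .
\]

For the second statement, choose $\Psi_j$ with trace $\sqrt{s_-}+f_j$ and $\nabla\Psi_j-P(h,\Psi_j)\to0$ in $L^2$. As $|P|^2\leq1/(4h)$, the $\Psi_j$ are bounded in $W^{1,3/2}$ on every half-disc. A weak limit $\Psi$ has trace $\sqrt{s_-}+f$ and solves $\nabla\Psi=P(h,\Psi)$. By uniqueness for ordinary differential equations, a solution is determined by its value at $(0,1)$. The solutions $0$ and $\pm V(s-s_0,h)$ take all real values there, so $\Psi$ is one of them.
\end{proof}

\section{Minimality of the crack front}\label{sec:front}

In this section we assume \eqref{hyp}.

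\begin{theorem}\label{thm:front}
There is $c_0>0$, depending only on $n$, such that for every ball $B\subset\Rn$ and every $v\in GSBD^2(B)$ with $\{v\neq U\}\Subset B$
\[
G(v,B)\geq G(U,B)+c_0\int_{J_v}(1-\nn_2^2)\dd\hn .
\]
Moreover, $G(v,B)=G(U,B)$ only if $v=U$ a.e.
\end{theorem}

We first construct the measure used to average over directions. Let $\vartheta_0$ and $\vartheta_1$ be the uniform measures on $\mathbb S^1\times\{0\}$ and on $\Sn$, normalised by $\int|\xi'|^3\dd\vartheta_i=2$. Set
\[
\vartheta:=(1-3\nu)\vartheta_0+3\nu\,\vartheta_1,\qquad \mathrm dm:=|\xi'|\dd\vartheta .
\]
These measures are nonnegative by \eqref{hyp}; for $n=2$ we have $\vartheta=\vartheta_0=\vartheta_1$, whatever the value of $\nu$. For $\xi_2\neq0$, which holds $m$-a.e., put
\[
\xi^*:=\frac{(\xi_2,-\xi_1,0)}{|\xi'|}\in\xi^\perp,\qquad s_\xi(x):=x_1-\frac{\xi_1}{\xi_2}x_2=\frac{|\xi'|}{\xi_2}\,x\cdot\xi^* .
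\]
Thus $s_\xi(x)$ is the first coordinate of the point where the line $x+\R\xi$ crosses $\{x_2=0\}$. Finally, let $p(s):=\kappa s^{-1/2}$ for $s>0$ and $p(s):=0$ for $s\leq0$.

\begin{lemma}\label{lem:measure}
The following properties hold.
\begin{itemize}
\item[1.] $\displaystyle\int p(s_\xi(x))\,\xi\otimes\xi\dd m(\xi)=\Sigma(x)$ whenever $x_2\neq0$.
\item[2.] $\displaystyle\int|\xi_2||\nn\cdot\xi|\dd m(\xi)\leq1-c_0(1-\nn_2^2)$ for every $\nn\in\Sn$, with $c_0=c_0(n)>0$.
\item[3.] For every symmetric matrix field $\eta\in L^2(\Rn)$ with compact support,
\[
\frac1{4(2\pi)^{n-1}}\int\!\!\int_{\xi^\perp}|\zeta\cdot\xi^*|\,|\hat\eta(\zeta)\xi\cdot\xi|^2\dd\zeta\dd\vartheta(\xi)\leq\int_{\Rn}\C\eta:\eta\dd x .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $g$ be a standard Gaussian vector in $\Rn$, and let
\[
c_n:=\frac{\mathcal H^{n-2}(\mathbb S^{n-2})}{\hn(\Sn)}=\frac{\Gamma(\frac n2)}{\sqrt\pi\,\Gamma(\frac{n-1}2)} .
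\]
By homogeneity,
\begin{equation}\label{mom}
\fint_{\Sn}|\xi'|^3=\frac{\mathbb E|g'|^3}{\mathbb E|g|^3}=\frac{\Gamma(\frac52)\Gamma(\frac n2)}{\Gamma(\frac{n+3}2)}=\frac{3\pi c_n}{n^2-1} .
\end{equation}
Likewise $\int|\xi'|\xi_j^2\dd\vartheta_1=2\,\mathbb E|g'|/\mathbb E|g'|^3=\frac23$ for $j\geq3$. Consequently
\begin{equation}\label{second}
\int\xi\otimes\xi\dd m=\operatorname{diag}(1,1,2\nu,\dots,2\nu).
\end{equation}

\emph{Property 1.} The measure $m$ is invariant under rotations of $\xi'$ and under reflections of the other coordinates. So $a:=\xi_1/\xi_2$ has density $1/(\pi(1+a^2))$ and is independent of $(|\xi'|,\xi'')$. By \eqref{second}, the upper left $2\times2$ block of the integral is
\begin{equation}\label{flamant}
\frac2\pi\int_\R\frac{p(x_1-ax_2)}{(1+a^2)^2}\begin{pmatrix}a^2&a\\a&1\end{pmatrix}\dd a .
\end{equation}
The remaining diagonal entries equal $\nu$ times the trace of this block, and all other entries vanish. For $x_2>0$ we have $Z(z)=\frac i\pi\int\frac{p(s)}{z-s}\dd s$. Substituting $s=x_1-ax_2$ gives
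\[
\re Z=\frac1\pi\int_\R\frac{p(x_1-ax_2)}{1+a^2}\dd a,\qquad x_2Z'=\frac1\pi\int_\R p(x_1-ax_2)\frac{-2a+i(1-a^2)}{(1+a^2)^2}\dd a .
\]
Hence \eqref{flamant} agrees with \eqref{stress}. The case $x_2<0$ follows by reflection.

\emph{Property 2.} By \eqref{second},
\[
1-\int|\xi_2||\nn\cdot\xi|\dd m=\frac12\int\big(|\xi_2|-|\nn\cdot\xi|\big)^2\dd m+\frac{1-2\nu}2|\nn''|^2 .
\]
The integrand on the right is at least $\frac14(M\xi\cdot\xi)^2$, where $M:=e_2\otimes e_2-\nn\otimes\nn$. By equivalence of norms, applied to $\vartheta_0$ and $\vartheta_1$ separately, $\int(M\xi\cdot\xi)^2\dd m\geq c(n)(M_{12}^2+M_{22}^2)$. We conclude since $M_{12}^2+M_{22}^2=\nn_1^2\nn_2^2+(1-\nn_2^2)^2\geq\nn_1^2$.

\emph{Property 3.} Let $M(\zeta)$ be the restriction of $\hat\eta(\zeta)$ to $\zeta^\perp$. Let $I_i$ be the left-hand side with $\vartheta_i$ in place of $\vartheta$. The measure $\vartheta_0$ is $1/\pi$ times arc length, and almost every $\zeta$ is orthogonal to exactly two of its directions. Since $|\hat\eta(\zeta)\xi\cdot\xi|\leq|M(\zeta)|$ for $\xi\perp\zeta$, polar coordinates in $\zeta'$ give
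\[
I_0\leq(2\pi)^{-n}\int_{\Rn}|M|^2\dd\zeta .
\]
In $I_1$ we bound $|\zeta\cdot\xi^*|$ by $|\zeta|$. Exchanging the two vectors of an orthonormal pair, we get
\[
\fint_{\Sn}\int_{\xi^\perp}|\zeta||\hat\eta\xi\cdot\xi|^2\dd\zeta\dd\xi=c_n\int_{\Rn}\fint_{\Sn\cap\zeta^\perp}|M\xi\cdot\xi|^2\dd\xi\dd\zeta=c_n\int_{\Rn}\frac{2|M|^2+|\tr M|^2}{n^2-1}\dd\zeta .
\]
By \eqref{mom} the mass of $\vartheta_1$ is $2(n^2-1)/(3\pi c_n)$. Thus
\[
I_1\leq(2\pi)^{-n}\int_{\Rn}\Big(\frac23|M|^2+\frac13|\tr M|^2\Big)\dd\zeta .
\]
Therefore the left-hand side of property~3 is at most $(2\pi)^{-n}\int\big((1-\nu)|M|^2+\nu|\tr M|^2\big)\dd\zeta$. For $n=2$ this is just the bound on $I_0$, because $|\tr M|=|M|$. We conclude by \eqref{relax}, applied to the real and imaginary parts of $\hat\eta$, and by Plancherel's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:front}]
Extend $v$ by $U$ outside $B$. Then $\eta:=e(v)-e(U)$ is in $L^2(\Rn)$ and has compact support.

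\smallskip
\paragraph{\bf Step 1. One direction.}
Fix $\xi$ with $\xi_2\neq0$. For $y\in\xi^\perp$, let $N_\xi(y)$ be the number of points of $J_v$ on the line $y+\R\xi$. Let $S_\xi(y)$ be the sum of the jumps of $t\mapsto v(y+t\xi)\cdot\xi$, and let
\[
X_\xi(y):=\int_\R\eta(y+t\xi)\xi\cdot\xi\dd t .
\]
Then $N_\xi\geq\chi_{\{S_\xi\neq0\}}$ a.e. The slices of $(v-U)\cdot\xi$ have compact support, so their derivatives have total mass zero. This means that, for a.e.\ $y$,
\begin{equation}\label{jumps}
S_\xi=8\kappa|\xi_2|\Big(\sqrt{(s_\xi)_-}+f_\xi\Big),\qquad\text{where } f_\xi:=-\frac{X_\xi}{8\kappa|\xi_2|} .
\end{equation}
On $\xi^\perp$ we use the coordinates $s=s_\xi(y)$ and $\tilde y\in\{\xi,\xi^*\}^\perp$, so that $\mathrm dy=\frac{|\xi_2|}{|\xi'|}\dd s\dd\tilde y$. There is no variable $\tilde y$ if $n=2$. The Fourier transform of $X_\xi$ is the restriction of $\hat\eta\xi\cdot\xi$ to $\xi^\perp$. Hence
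\[
E(\xi):=\frac14\int[X_\xi(\cdot,\tilde y)]^2\dd\tilde y=\frac1{4(2\pi)^{n-1}}\int_{\xi^\perp}|\zeta\cdot\xi^*||\hat\eta\xi\cdot\xi|^2\dd\zeta ,
\]
which is finite for $m$-a.e.\ $\xi$ by Lemma~\ref{lem:measure}. For such $\xi$ define
\begin{equation}\label{D}
D_v(\xi):=\frac{\xi_2^2}{|\xi'|}\int\delta\big(f_\xi(\cdot,\tilde y)\big)\dd\tilde y+|\xi_2|\int_{\xi^\perp}\big(N_\xi-\chi_{\{S_\xi\neq0\}}\big)\dd y .
\end{equation}
Both integrands are nonnegative, the first by Lemma~\ref{lem:line}. Insert \eqref{delta} and \eqref{jumps}, and recall that $4/\pi=16\kappa^2$. We obtain
\begin{equation}\label{D2}
D_v(\xi)=\frac{E(\xi)}{|\xi'|}+2\int_{\Rn}p(s_\xi(x))\,\eta\xi\cdot\xi\dd x+|\xi_2|\int_{\xi^\perp}\big(N_\xi-\chi_{\{s_\xi<0\}}\big)\dd y .
\end{equation}
For a.e.\ $y$, $\chi_{\{s_\xi<0\}}$ is the number of points of $H$ on $y+\R\xi$. Since $J_v$ and $H$ essentially agree outside $B$, the area formula shows that the last integral equals
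\[
\int_{J_v\cap B}|\nn\cdot\xi|\dd\hn-|\xi_2|\,\hn(H\cap B).
\]

\smallskip
\paragraph{\bf Step 2. Averaging.}
We integrate \eqref{D2} with respect to $m$ and use properties 1 and 2 of Lemma~\ref{lem:measure}. Fubini's theorem applies to the middle term because $p\geq0$ and $\tr\Sigma\in L^2_{\rm loc}$. Since
\[
G(v,B)-G(U,B)=\int(\C\eta:\eta+2\Sigma:\eta)\dd x+\hn(J_v\cap B)-\hn(H\cap B),
\]
we get
\begin{equation}\label{deficit}
\begin{split}
G(v,B)-G(U,B)\geq{}&\int D_v\dd m+c_0\int_{J_v}(1-\nn_2^2)\dd\hn\\
&+\Big(\int\C\eta:\eta\dd x-\int E\dd\vartheta\Big).
\end{split}
\end{equation}
The last term is nonnegative by property~3. This proves the inequality.

\smallskip
\paragraph{\bf Step 3. Uniqueness.}
If $G(v,B)=G(U,B)$, all three terms in \eqref{deficit} vanish. Lemma~\ref{lem:line} gives $X_\xi=0$, hence $E(\xi)=0$, for a.e.\ $\xi$. The third term then gives $\eta=0$, and the second shows that $J:=(J_v\cup H)\cap B$ has normal $\pm e_2$ a.e.

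If $\xi\perp e_2$, almost every line parallel to $\xi$ misses $J$, so $(v-U)\cdot\xi=0$. Thus $v-U=w\,e_2$ for a scalar function $w$. If $\xi_2\neq0$, the slices of $w$ in the direction $\xi$ are piecewise constant and jump only on $J$. Hence the total variation of $\mathrm D_\xi\arctan w$ is at most $\pi|\xi_2|\hn(J)$. Letting $\xi\to e_1$ we get $\mathrm D_1\arctan w=0$. As $w$ has compact support, $w=0$.
\end{proof}

\begin{corollary}\label{cor:irwin}
Let $\Omega\Subset B$, with $B$ a ball.
\begin{itemize}
\item[1.] If $k\neq0$ and $v\in GSBD^2(B)$ equals $kU$ outside $\Omega$, then
\[
\int_B\big(\C e(kU):e(kU)-\C e(v):e(v)\big)\dd x\leq k^2\,\hn(J_v\sm H).
\]
\item[2.] If $t'\leq t$, then $U(\cdot-te_1)$ is the only minimiser of
\[
\int_B\C e(v):e(v)\dd x+\hn\big(J_v\sm(H+t'e_1)\big)
\]
among the $v\in GSBD^2(B)$ equal to $U(\cdot-te_1)$ outside $\Omega$.
\end{itemize}
\end{corollary}

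\begin{proof}
For $K=H$ or $K=H+t'e_1$ we have $\hn(J_v\sm K)\geq\hn(J_v)-\hn(K\cap B)$, with equality if $J_v$ essentially contains $K\cap B$. Apply Theorem~\ref{thm:front} to $v/k$ and to $v(\cdot+te_1)$, respectively.
\end{proof}

\section{Decay of the distance from a crack tip in annuli}\label{sec:annuli}

From now on $n=2$. Let $(u,K)$ be a topological minimiser in $\Omega$, let $\ol B_{e^{t+1}}(x)\subset\Omega$, and set $I_t:=(t-1,t+1)$. Suppose that, for some $\varphi\in W^{2,\infty}(I_t)$,
\begin{equation}\label{arc}
K\cap\{e^{t-1}<|\cdot-x|<e^{t+1}\}=\{x-e^{s+i\varphi(s)}:s\in I_t\}.
\end{equation}
The stress $\sigma$ is divergence free in the whole disc, so $\sigma=\operatorname{cof}\mathrm D^2w$ with $w\in H^2$. The function $w$ is biharmonic outside $K$. Since $\sigma\nn=0$, its gradient is constant along the arc \eqref{arc}. We subtract an affine function so that $w$ and $\nabla w$ vanish on the arc. Set
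\[
W(s,\theta):=e^{-3s/2}\,w\big(x+e^{s+i(\theta+\varphi(s))}\big)\qquad\text{for }s\in I_t,\ |\theta|\leq\pi,
\]
and
\[
d(x,t):=\|\varphi'\|_{W^{1,\infty}(I_t)}+\min_\pm\|W\mp W_0\|_{L^\infty(I_t\times(-\pi,\pi))} .
\]
We put $d(x,t):=+\infty$ if \eqref{arc} fails. This quantity is compatible with rotations and rescalings. If $\Omega=\R^2$, it vanishes for all $t$ exactly when the pair is a crack tip with vertex $x$. We write $d_j$ for the quantity associated with $(u_j,K_j)$.

\begin{lemma}\label{lem:d}
The following properties hold.
\begin{itemize}
\item[1.] If $d(x,t)\leq1$, then $\varphi'$ and $W$ are bounded in every $C^k$ norm, for $s$ in a compact subinterval of $I_t$ and $|\theta|\leq\pi$. The bounds do not depend on the pair.
\item[2.] Let topological minimisers $(u_j,K_j)$ converge to $(u,K)$ in an open set containing $\ol B_{e^{t+1}}(x)$. If $x_j\to x$ and $d_j(x_j,t)\leq\eps\leq1$, then $d(x,t)\leq\eps$.
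\item[3.] If minimisers converge in $\R^2$ to a crack tip with vertex $0$, then $d_j(0,t)\to0$ locally uniformly in $t$.
\end{itemize}
\end{lemma}

\begin{proof}
Property 1 follows from \eqref{boot}. Property 2 follows from property 1 and the Arzel\`a--Ascoli theorem.

For property 3 we may assume that the limit is $(U,H)$. Let $x\in H\sm\{0\}$. For small $r$, the mean rigid motions of $U$ on the two halves of $B_r(x)$ differ on this disc by $8\kappa\sqrt{|x|}\,e_2+O(r)$, which is much larger than $\sqrt r$. By Korn's inequality on each side, the same holds for $u_j$ in $B_r(x_j)$ when $j$ is large, where $K_j\ni x_j\to x$. So Theorem~\ref{thm:FLS} applies after rescaling. By \eqref{boot}, the cracks and the stresses on each side converge smoothly away from the origin.
\end{proof}

We record the equilibrium equations in terms of $W$ and $\psi:=\varphi'$. With $\partial_\psi:=\partial_s-\psi\,\partial_\theta$, the biharmonic equation and its boundary conditions read
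\begin{equation}\label{bih}
L_\psi W:=\big((\partial_\psi-\tfrac12)^2+\partial_\theta^2\big)\big((\partial_\psi+\tfrac32)^2+\partial_\theta^2\big)W=0,\qquad W=W_\theta=0\ \text{ for }\theta=\pm\pi .
\end{equation}
On the crack the stress is uniaxial, so $\sigma:e(u)=(\Delta w)^2=e^{-s}(1+\psi^2)^2W_{\theta\theta}^2$. The curvature of the arc is $e^{-s}(\psi'+\psi+\psi^3)(1+\psi^2)^{-3/2}$. Hence, with a fixed sign that plays no role,
\begin{equation}\label{curv}
\psi'+\psi+\psi^3=\pm(1+\psi^2)^{7/2}\big(W_{\theta\theta}^2(s,\pi)-W_{\theta\theta}^2(s,-\pi)\big).
\end{equation}
Since $W_0''(\pm\pi)=0$, the right-hand side is quadratic in $W\mp W_0$.

The last equation is a balance of forces. Take $x=0$ and $t=0$. Consider the inner variation along $\phi(|\cdot|)\,e$, where $e\in\R^2$ and $\phi$ passes from $1$ to $0$ inside the annulus. It only translates the inner disc, so no regularity is needed there. As $\phi$ and $e$ are arbitrary, we get
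\begin{equation}\label{J}
\mathcal J(u):=\int_{\partial B_1}\Big((\sigma:e(u))\,y-2(\nabla u)^T\sigma y\Big)\dd\ho(y)=-\tau ,
\end{equation}
where $\tau$ is the outward unit tangent to $K$ on $\partial B_1$. Adding a rigid motion to $u$ does not change $\mathcal J(u)$, because $\int_{\partial B_1}\sigma y\dd\ho=0$. For the displacement with Airy function $k_0w_0+k_1w_1$, the classical evaluation of the $J$-integrals \cite{BR,HB} gives, in our normalisation,
\begin{equation}\label{Jmodes}
\mathcal J=(k_0^2+k_1^2,\,-2k_0k_1).
\end{equation}

\begin{proposition}\label{prop:decay}
For every $b\in(0,\frac12)$ there are $\eps_b\in(0,\kappa)$ and $C_b>0$ with the following property. If a topological minimiser satisfies $d(x,t)\leq\eps_b$ for all $t\in[t_1,t_2]$, then on this interval
\[
d(x,t)\leq C_b\,\omega(t),\qquad\text{where }\omega(t):=e^{-\frac78(t-t_1)}+e^{-b(t_2-t)} .
\]
\end{proposition}

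\begin{proof}
We take $x=0$ and write $d(t)$. Let $\ell(s):=\max\{e^{bs},e^{-7s/8}\}$. We claim that there are $T$ and $\eps_b$ such that
\begin{equation}\label{three}
d\leq\eps_b\ \text{ on }[t-T,t+T]\quad\Longrightarrow\quad d(t)\leq\frac12\sup_{|s|\leq T}\frac{d(t+s)}{\ell(s)} .
\end{equation}
This implies the statement. Indeed, let $\Lambda:=\sup_{[t_1,t_2]}d/\omega$. Since $\omega(t+s)\leq\ell(s)\omega(t)$, \eqref{three} gives $d/\omega\leq\Lambda/2$ at distance at least $T$ from the endpoints. At the other points $d/\omega\leq e^T$. Thus $\Lambda\leq e^T$.

Suppose that the claim is false. After rescaling, there are topological minimisers with
\[
0<\delta_j:=d_j(0)\to0,\qquad d_j(s)\leq\min\{1/j,\ 2\delta_j\ell(s)\}\quad\text{for }|s|\leq j .
\]
Rotating and changing sign, we may assume that $\varphi_j(0)=0$ and that $W_j$ is close to $+W_0$.

On every bounded interval, $\psi_j$ and $W_j-W_0$ are $O(\delta_j)$ uniformly and are bounded in every $C^k$. By interpolation they are $O(\delta_j^{3/4})$ in every $C^k$. Then \eqref{curv} gives $\psi_j'+\psi_j=O(\delta_j^{3/2})$ in $C^k_{\rm loc}$. Along a subsequence, $\psi_j/\delta_j$ therefore converges in $C^\infty_{\rm loc}$ to a multiple of $e^{-s}$. This multiple is bounded by $2\ell$ on $\R$, so it is zero. Hence
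\begin{equation}\label{straight}
\varphi_j=o(\delta_j)\quad\text{in }C^k_{\rm loc}(\R),\text{ for every }k .
\end{equation}

By \eqref{bih} and \eqref{straight}, $L_0(W_j-W_0)=(L_0-L_{\psi_j})W_j=o(\delta_j)$ in $C^k_{\rm loc}$. By the estimates for the Dirichlet problem \cite{ADN}, a subsequence of $(W_j-W_0)/\delta_j$ converges smoothly on compact subsets of $\R\times[-\pi,\pi]$. Its limit $\dot W$ solves \eqref{bih} with $\psi=0$ and satisfies $|\dot W|\leq2\ell(s)$. Moreover $\dot W\neq0$, by \eqref{straight} and the definition of $\delta_j$. Lemma~\ref{lem:app} in the Appendix gives
\[
r^{3/2}\,\dot W(\log r,\theta)=a_0w_0+a_1w_1\qquad\text{with }(a_0,a_1)\neq(0,0).
\]

On $\partial B_1\sm\{-e_1\}$, the Airy function of $u_j$ thus agrees with $(1+\delta_ja_0)w_0+\delta_ja_1w_1$ up to $o(\delta_j)$, together with its derivatives of order at most three. These derivatives determine $e(u_j)$ and $\mathrm D^2u_j$, hence $\nabla u_j$ on the circle up to a constant skew matrix. By \eqref{Jmodes},
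\[
\mathcal J(u_j)=e_1+2\delta_j(a_0,-a_1)+o(\delta_j).
\]
On the other hand, \eqref{J} and \eqref{straight} give $\mathcal J(u_j)=e_1+o(\delta_j)$. This is a contradiction.
\end{proof}

\section{Regularity of minimisers at crack tips}\label{sec:tip}

Let $\eps_0$ be the constant $\eps_b$ for $b=1/4$. The first result is a rigidity statement in which nothing is assumed near the origin.

\begin{proposition}\label{prop:liouville}
Let $(u,K)$ be a topological minimiser in $\R^2$ with $d(0,t)\leq\eps_0$ for all $t>0$. Then $(u,K)$ is a crack tip.
\end{proposition}

\begin{proof}
Letting $t_2\to\infty$ in Proposition~\ref{prop:decay} gives $d(0,t)\leq Ce^{-7t/8}$. In particular $\varphi$ has a limit at $+\infty$, which is $0$ after a rotation. We may also assume that $W\to+W_0$. By interpolation, $\varphi$, $W-W_0$ and all their derivatives are $O(e^{-3s/4})$ as $s\to\infty$.

\smallskip
\paragraph{\bf Step 1. Exchanging $u$ and $U$ in a large disc.}
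Rescale at $(0,R)$, with $R$ large, and let $A:=B_2\sm\ol B_1$. For a function $\phi$ of $\log|z|$, let $\Phi_\phi(z):=ze^{i\phi}$. This map preserves every circle centred at $0$. For $g\colon A\sm H\to\R^2$ of class $C^1$ up to each side of $H$, let $\mathcal F(\phi,g)$ be the energy in $A$ of the pair
\[
\big((U+g)\circ\Phi_\phi^{-1},\ \Phi_\phi(H)\big).
\]
After a change of variables, the integrands in $\mathcal F$ are smooth functions of $(\phi,\phi',\nabla g)$. Hence, for small $C^1$ norms and for a linear functional $\mathcal L$,
\begin{equation}\label{taylor}
\mathcal F(\phi,g)=\mathcal F(0,0)+\mathcal L(\phi,g)+O\big(\|\phi\|_{C^1}^2+\|g\|_{C^1}^2\big).
\end{equation}

The second derivatives of $u$ are linear combinations of the first derivatives of $\sigma$. So, after subtracting a rigid motion, the rescaled pair is represented in $A$ by some $(\phi,g)$ with $C^1$ norm $O(R^{-3/4})$. Fix a radial cut-off function $\beta$, equal to $1$ near $\partial B_1$ and to $0$ near $\partial B_2$. By \eqref{taylor},
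\[
\mathcal F(\beta\phi,\beta g)+\mathcal F\big((1-\beta)\phi,(1-\beta)g\big)=\mathcal F(\phi,g)+\mathcal F(0,0)+O(R^{-3/2}).
\]

Scaling back, we obtain two pairs. The first, $(v_R,K_R)$, equals $(u,K)$ in $B_R$, up to a rigid motion, and equals $(U,H)$ outside $B_{2R}$. In the second the roles of $(u,K)$ and $(U,H)$ are reversed. The sum of their energies in $B_{2R}$ is
\[
G(u,K,B_{2R})+G(U,H,B_{2R})+O(R^{-1/2}).
\]
Up to a rigid motion, the second pair is a topological competitor for $(u,K)$, because $\R^2\sm(K\cup B_{2R})$ is connected. Hence
\[
G(v_R,K_R,B_{2R})\leq G(U,H,B_{2R})+CR^{-1/2}.
\]
Applying \eqref{deficit} to $v_R$, we find
\begin{equation}\label{vanish}
\ho\big((K\sm J_u)\cap B_R\big)+c_0\int_{J_u\cap B_R}(1-\nn_2^2)\dd\ho+\int D_{v_R}\dd m\leq CR^{-1/2}.
\end{equation}

\smallskip
\paragraph{\bf Step 2. The crack is a half-line.}
Let $R\to\infty$ in \eqref{vanish}. Then $K=J_u$ up to a null set, and $K$ has a horizontal tangent a.e. In particular its smooth unbounded arc is a half-line $H'$, contained in some line $\{x_2=c\}$. Moreover, along a sequence of radii, $D_{v_R}(\xi)\to0$ for a.e.\ $\xi$.

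Fix such a $\xi$, with $\xi_2\neq0$. The sets $K_R\sm B_R$ and $K\sm B_R$ lie in a sector of vanishing aperture around $H$. Thus, for $y$ in a bounded set and $R$ large, the functions $N_\xi$ and $S_\xi$ of $v_R$ coincide with those of $u$. By \eqref{jumps}, \eqref{D} and Lemma~\ref{lem:line},
\begin{equation}\label{shadow}
\#\big(K\cap(y+\R\xi)\big)=\chi_{\{s_\xi(y)<s_0\}}\qquad\text{for a.e.\ }y\in\xi^\perp,
\end{equation}
for some $s_0=s_0(\xi)\in\R$. The alternative $S_\xi=0$ is excluded because $H'\subset K$.

Suppose that some $x\in K$ has $x_2\neq c$. Then there are a disc $B'$ centred at $x$, disjoint from $H'$, and an open set of directions $\xi$, such that all lines through $B'$ in these directions meet $H'$. The set $K\cap B'$ has positive length and horizontal tangents, so its projection along $\xi$ has positive measure. The corresponding lines meet $K$ twice, against \eqref{shadow}. Therefore $K\subset\{x_2=c\}$.

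Now \eqref{shadow} says that $K$ is a half-line up to a null set. Since $K$ is closed and has positive length near each of its points, it is a half-line. We conclude by Theorem~\ref{thm:LLN}.
\end{proof}

\begin{proposition}\label{prop:allscales}
Let $(u_j,K_j)$ be minimisers converging in $\R^2$ to a crack tip with vertex $0$. Then for $j$ large there is $x_j\in\ol B_1$ such that $d_j(x_j,t)\leq\eps_0$ for all $t\leq0$.
\end{proposition}

\begin{proof}
Let $\varrho_j$ be the smallest $\varrho\in[0,1]$ for which some $x\in\ol B_1$ satisfies $d_j(x,t)\leq\eps_0$ for all $t\in(\log\varrho,0]$. By Lemma~\ref{lem:d}, the minimum is attained at some point $x_j$, and $\varrho_j\to0$. By property~2 of that lemma, all small circles around a limit point of $(x_j)$ meet the limit half-line exactly once. Hence $x_j\to0$.

Assume that $\varrho_j>0$ along a subsequence. By Theorem~\ref{thm:comp}, a subsequence of the rescalings at $(x_j,\varrho_j)$ converges to a topological minimiser in $\R^2$, with $d(0,t)\leq\eps_0$ for all $t>0$. By Proposition~\ref{prop:liouville} it is a crack tip, with some vertex $x_*$. Set $x_j':=x_j+\varrho_jx_*$. We claim that
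\begin{equation}\label{better}
\sup\big\{d_j(x_j',t):\log\varrho_j-1\leq t\leq0\big\}\to0 .
\end{equation}
Since $x_j'\to0$, this contradicts the definition of $\varrho_j$.

Let $t_j$ be any sequence in this range. By property~3 of Lemma~\ref{lem:d}, it suffices to show that every limit of the rescalings at $(x_j',e^{t_j})$ is a crack tip with vertex $0$. Up to a subsequence, there are three cases. If $t_j-\log\varrho_j$ is bounded, the claim follows from the choice of $x_*$. If $t_j$ is bounded, it follows from the assumption and from $x_j'\to0$. Otherwise $t_j-\log\varrho_j\to+\infty$ and $t_j\to-\infty$. Then Proposition~\ref{prop:decay} gives $d_j(x_j,t_j+s)\to0$ for every $s$, while $e^{-t_j}|x_j'-x_j|\to0$. So the limit satisfies $d(0,s)=0$ for every $s$. This proves \eqref{better}.
\end{proof}

We can now prove the regularity theorem.

\begin{theorem}\label{thm:tip}
There are $\eps,\gamma\in(0,\frac12)$, depending only on $\C$, with the following property. Let $(u,K)$ be a minimiser in $B_r(x_0)\subset\R^2$. Assume that the Hausdorff distance between $K$ and a radius of $B_r(x_0)$ is at most $\eps r$. Then there is $\bar x\in B_{\gamma r/2}(x_0)$ such that:
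\begin{itemize}
\item[1.] $K\cap B_{\gamma r}(\bar x)$ is a single arc with endpoint $\bar x$, which meets each circle $\partial B_\varrho(\bar x)$, $0<\varrho<\gamma r$, exactly once;
\item[2.] the arc is of class $C^\infty$ away from $\bar x$, and of class $C^{1,\alpha}$ up to $\bar x$ for every $\alpha<1$;
\item[3.] as $\varrho\to0$, the rescalings at $(\bar x,\varrho)$ converge to a single crack tip.
\end{itemize}
\end{theorem}

\begin{proof}
We may assume that the disc is $B_1$ and that the radius is $H\cap B_1$.

\smallskip
\paragraph{\bf Part 1. Choice of the endpoint.}
We show that, for suitable $\eps$ and $\gamma$, there is $\bar x\in\ol B_{1/2}$ with
\begin{equation}\label{all}
d(\bar x,t)\leq\eps_0\qquad\text{for all }t\leq\log\gamma .
\end{equation}
Otherwise, take counterexamples $(u_j,K_j)$ for $\eps=\gamma=1/j$. A subsequence converges to a topological minimiser in $B_1$ with crack $H\cap B_1$. By Theorems~\ref{thm:comp} and~\ref{thm:LLN}, its rescalings at $(0,\varrho_k)$ converge to a crack tip with vertex $0$, for some $\varrho_k\to0$. Choose $j_k\geq1/\varrho_k$ so large that the rescalings of $(u_{j_k},K_{j_k})$ at $(0,\varrho_k)$ have the same limit. For large $k$, Proposition~\ref{prop:allscales} then gives \eqref{all} for $(u_{j_k},K_{j_k})$, a contradiction.

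Keeping $\gamma$ fixed, we have $\bar x\to0$ as $\eps\to0$. Indeed, as in the previous proof, all small circles around a limit point meet $H$ exactly once. We decrease $\eps$ so that $|\bar x|<\gamma/2$.

\smallskip
\paragraph{\bf Part 2. Regularity up to the endpoint.}
Property 1 follows from \eqref{all} and \eqref{arc}, and smoothness away from $\bar x$ follows from \eqref{boot}. Letting $t_1\to-\infty$ in Proposition~\ref{prop:decay}, we get
\begin{equation}\label{rate}
d(\bar x,\log\varrho)\leq C(\varrho/\gamma)^{1/4}\qquad\text{for }\varrho\leq\gamma .
\end{equation}
Thus $d(\bar x,t)\to0$ as $t\to-\infty$, and Proposition~\ref{prop:decay} applies near $-\infty$ for every $b<1/2$. By interpolation, $\psi$, $W\mp W_0$ and their derivatives are $O(e^{bs})$ as $s\to-\infty$, for every $b<1/2$. In particular $\varphi$ has a limit, which gives property 3.

By \eqref{curv}, the curvature at distance $\varrho$ from $\bar x$ is $O(\varrho^{2b-1})$, and arc length from $\bar x$ is comparable to $\varrho$. Hence the unit tangent is H\"older continuous with exponent $2b$ up to $\bar x$.
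\end{proof}

\begin{remark}
By property 3, at $\bar x$ the sliding stress intensity factor vanishes and the opening one has the critical modulus. These are the principle of local symmetry and Griffith's criterion. The theorem applies at every point where just one blow-up of $K$ is a half-line.
\end{remark}

\begin{corollary}
Let $(u,K)$ be a minimiser in $\R^2$. If $K/R_j$ converges locally to $H$ for some $R_j\to\infty$, then $(u,K)$ is a crack tip.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:tip} in $B_{R_j}$. The discs $B_{\gamma R_j}(\bar x_j)$ exhaust the plane, and each contains exactly one endpoint of $K$. So $\bar x_j=\bar x$ for large $j$. By \eqref{rate}, $d(\bar x,t)\leq C(e^t/R_j)^{1/4}\to0$ for every $t$.
\end{proof}

Finally, we return to the Dirichlet problem. There is an open set of data for which every solution has a regular tip.

\begin{corollary}
There is $\eps'>0$ with the following property. Let $\|g\|_{H^1(B_2;\R^2)}\leq\eps'$, and let $u$ minimise $G(\cdot,B_2)$ among the functions in $GSBD^2(B_2)$ equal to $U+g$ outside $B_1$. Then the conclusions of Theorem~\ref{thm:tip} hold for $u$, with $x_0=0$ and $r=1/2$.
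\end{corollary}

\begin{proof}
Let $g_j\to0$ in $H^1$, and let $u_j$ be corresponding solutions, with closed cracks $K_j$ in $B_1$. Then $v_j:=u_j-g_j$ equals $U$ outside $B_1$, and $\limsup_jG(v_j,B_2)\leq G(U,B_2)$.

By \cite[Theorem 1.1]{CC21}, a subsequence of $v_j$ converges a.e.\ outside the set where $|v_j|\to\infty$. The limit $v$, extended by $0$ to that set, is in $GSBD^2(B_2)$, and both terms of the energy are lower semicontinuous on open sets. Theorem~\ref{thm:front} gives $v=U$. Hence $u_j\to U$ a.e.\ along a subsequence, and the length of $J_{u_j}$ outside any neighbourhood of $H$ tends to $0$.

Let $K$ be a limit of $K_j$ in $B_1$, as in Theorem~\ref{thm:comp}. Lower semicontinuity of length gives $K\subset H$. Conversely, $U\in H^1_{\rm loc}(B_1\sm K;\R^2)$, so $H\cap B_1\subset K$. Thus Theorem~\ref{thm:tip} applies in $B_{1/2}$ for large $j$.
\end{proof}

\appendix
\section{Biharmonic functions in the slit plane}

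We prove the Liouville property used in Proposition~\ref{prop:decay}. The argument is the classical complex-variable one.

\begin{lemma}\label{lem:app}
Let $Y$ be biharmonic in $\R^2\sm H$ and smooth up to each side of $H\sm\{0\}$, with $Y=0$ and $\nabla Y=0$ on both sides. Assume that $|Y|\leq Cr^{3/2}\max\{r^b,r^{-7/8}\}$ for some $b\in(0,\frac12)$. Then $Y$ is a linear combination of the functions $w_0$ and $w_1$ in \eqref{modes}.
\end{lemma}

\begin{proof}
By rescaled elliptic estimates, each derivative of $Y$ is bounded by a power of $r+1/r$, up to a constant. The slit plane is simply connected, so there is a holomorphic $g$ with $2\re g'=\Delta Y$. Then $Y-x_2\im g$ is harmonic, and
\[
Y=\re f+x_2\im g
\]
with $f$ holomorphic. Both $f$ and $g$ are smooth up to each side of $H\sm\{0\}$. Together with their derivatives, they also grow at most like powers of $r+1/r$.

The boundary conditions say that $\re f=0$ and $\im(g-f')=0$ on both sides. As functions of $\sqrt z$ in the right half-plane, $if$ and $g-f'$ are therefore real on the imaginary axis minus the origin. By Schwarz reflection they extend to the punctured plane, and by the growth bounds they are Laurent polynomials in $\sqrt z$. Hence $Y$ is a finite sum $\sum_kr^{k/2}Y_k(\theta)$, with $k\in\mathbb Z$. Each term is biharmonic and satisfies $Y_k=Y_k'=0$ at $\pm\pi$. The bound on $Y$ leaves only $k=2$ and $k=3$.

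The function $Y_2$ is a combination of $\cos\theta$, $\sin\theta$, $\theta\cos\theta$ and $\theta\sin\theta$, and the boundary conditions force it to vanish. The function $Y_3$ is a combination of the sines and cosines of $\theta/2$ and $3\theta/2$. Here the boundary conditions leave exactly the span of
\[
3\cos\tfrac\theta2+\cos\tfrac{3\theta}2=4\cos^3\tfrac\theta2\qquad\text{and}\qquad\sin\tfrac\theta2+\sin\tfrac{3\theta}2=4\sin\tfrac\theta2\cos^2\tfrac\theta2 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions, I and II}, Comm. Pure Appl. Math. 12 (1959) and 17 (1964).

\bibitem{ABD} G. Alberti, G. Bouchitt\'e, G. Dal Maso, \emph{The calibration method for the Mumford--Shah functional and free-discontinuity problems}, Calc. Var. Partial Differential Equations 16 (2003).

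\bibitem{AM} J. Andersson, H. Mikayelyan, \emph{Regularity up to the crack-tip for the Mumford--Shah problem}, arXiv:1512.05094.

\bibitem{BCL} J.-F. Babadjian, A. Chambolle, A. Lemenant, \emph{Energy release rate for non-smooth cracks in planar elasticity}, J. \'Ec. polytech. Math. 2 (2015).

\bibitem{BIL} J.-F. Babadjian, F. Iurlano, A. Lemenant, \emph{Partial regularity for the crack set minimizing the two-dimensional Griffith energy}, J. Eur. Math. Soc. 24 (2022).

\bibitem{BD} A. Bonnet, G. David, \emph{Cracktip is a global Mumford--Shah minimizer}, Ast\'erisque 274 (2001).

\bibitem{BR} B. Budiansky, J. R. Rice, \emph{Conservation laws and energy-release rates}, J. Appl. Mech. 40 (1973).

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, Y. Sire, \emph{Variational problems with free boundaries for the fractional Laplacian}, J. Eur. Math. Soc. 12 (2010).

\bibitem{CCI} A. Chambolle, S. Conti, F. Iurlano, \emph{Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy}, J. Math. Pures Appl. 128 (2019).

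\bibitem{CC19} A. Chambolle, V. Crismale, \emph{Existence of strong solutions to the Dirichlet problem for the Griffith energy}, Calc. Var. Partial Differential Equations 58 (2019).

\bibitem{CC21} A. Chambolle, V. Crismale, \emph{Compactness and lower semicontinuity in $GSBD$}, J. Eur. Math. Soc. 23 (2021).

\bibitem{CFM} A. Chambolle, G. A. Francfort, J.-J. Marigo, \emph{Revisiting energy release rates in brittle fracture}, J. Nonlinear Sci. 20 (2010).

\bibitem{CFI} S. Conti, M. Focardi, F. Iurlano, \emph{Existence of strong minimizers for the Griffith static fracture model in dimension two}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019).

\bibitem{DM} G. Dal Maso, \emph{Generalised functions of bounded deformation}, J. Eur. Math. Soc. 15 (2013).

\bibitem{Dea} F. Deangelis, \emph{Solution of the Mumford--Shah conjecture}, arXiv:2609.26732.

\bibitem{DDF} F. Deangelis, C. De Lellis, M. Focardi, \emph{A remark on the global minimality of the cracktip}, arXiv:2610.33900.

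\bibitem{DFG} C. De Lellis, M. Focardi, S. Ghinassi, \emph{Endpoint regularity for 2d Mumford--Shah minimizers: on a theorem of Andersson and Mikayelyan}, J. Math. Pures Appl. 155 (2021).

\bibitem{FM} G. A. Francfort, J.-J. Marigo, \emph{Revisiting brittle fracture as an energy minimization problem}, J. Mech. Phys. Solids 46 (1998).

\bibitem{FLS} M. Friedrich, C. Labourie, K. Stinson, \emph{An epsilon-regularity result for Griffith almost-minimizers in the plane}, arXiv:2310.07670.

\bibitem{HB} T. K. Hellen, W. S. Blackburn, \emph{The calculation of stress intensity factors for combined tensile and shear loading}, Int. J. Fracture 11 (1975).

\bibitem{LL} C. Labourie, A. Lemenant, \emph{Uniform concentration property for Griffith almost-minimizers}, available on arXiv.

\bibitem{LLN} C. Labourie, A. Lemenant, M. Nahon, \emph{Regularity of planar Griffith minimizers with connected cracks through a monotonicity formula}, arXiv:2611.09562.

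\bibitem{OAI} OpenAI, \emph{Interior regularity of planar Mumford--Shah minimizers}, preprint (2026), github.com/openai/math.

\bibitem{Sha} V. A. Sharafutdinov, \emph{Integral Geometry of Tensor Fields}, VSP, Utrecht, 1994.

\bibitem{Sim} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\end{thebibliography}

\end{document}
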